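\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\operatorname{\mathbf{E}}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\Inf}{\mathbf{Inf}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\dk}{d_{\mathrm K}}
\newcommand{\tO}{\widetilde{O}}

\title{Deterministic approximate counting for low-degree\\
polynomial threshold functions in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
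Let $p$ be a degree-$d$ polynomial on $\{-1,1\}^n$ with $N$ monomials and $B$-bit integer coefficients. We show that $\Pr_x[p(x)\ge 0]$ can be computed deterministically, up to additive error $\eps$, in time
\[
\tO(NB)\cdot(1/\eps)^{2^{O(d)}}.
\]
For every fixed degree this is \emph{nearly linear in the length of the input} and polynomial in $1/\eps$. It improves the bound $O_{d,\eps}(1)\cdot\poly(n^d)$ of De and Servedio.

The main step replaces $p$, in near-linear time, by a polynomial in only $(1/\eps)^{2^{O(d)}}$ Boolean variables that has almost the same distribution. It rests on two tools.
\begin{itemize}
\item A non-adaptive regularity lemma. It finds a single set of $(1/\eps)^{2^{O(d)}}$ variables such that a typical restriction of them leaves $p$ anticoncentrated at the scale of its standard deviation.
\item A deterministic procedure for merging variables. It preserves smooth statistics of all polynomials in a given linear space at once.
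\end{itemize}
We obtain the same running time for Gaussian inputs, and a near-linear time approximation scheme for absolute moments. We also show that time $\poly(n^d,B,1/\eps)$, with an exponent independent of $d$, would imply superlinear lower bounds for logarithmic-depth circuits.
\end{abstract}

\section{Introduction}

Random sampling estimates the acceptance probability of a Boolean function to within $\pm\eps$ using $O(1/\eps^2)$ evaluations. Its cost is therefore linear in the size of the function's description and polynomial in $1/\eps$. A basic aim of unconditional derandomization is to find natural classes of functions for which a deterministic algorithm has these two properties as well.

We consider \emph{degree-$d$ polynomial threshold functions} (PTFs), which accept $x\in\{-1,1\}^n$ when $p(x)\ge0$, for a polynomial $p$ of degree at most $d$. Satisfiability is NP-hard already for $d=2$, so the error has to be additive. De and Servedio \cite{DS14} gave a deterministic algorithm for this problem with running time $O_{d,\eps}(1)\cdot\poly(n^d)$.

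\medskip\noindent{\bf Our main result.}
We achieve both properties of random sampling for every fixed $d$. Throughout, $\tO(T)$ means $T\cdot(\log 2T)^{O(1)}$, and all constants hidden by $O(\cdot)$ are absolute.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with the following guarantee. Its input is $\eps\in(0,1/2]$ and a multilinear polynomial $p$ of degree at most $d$, given as a list of $N$ monomials with integer coefficients of at most $B$ bits. It runs in time $\tO(NB)\cdot(1/\eps)^{2^{O(d)}}$ and outputs integers $y_1,\dots,y_M$ such that, for every $t\in\R$,
\[
\left|\frac{|\{i:y_i\ge t\}|}{M}-\Pr_{x\in\{-1,1\}^n}[p(x)\ge t]\right|\le\eps .
\]
\end{theorem}

Taking $t=0$ solves the counting problem. For fixed $d$ the time is $(NB)^{1+o(1)}$ whenever $\eps\ge (NB)^{-o(1)}$, and for any fixed $\alpha>0$ it is $O\big((NB)^{1+\alpha}\big)+(1/\eps)^{O_{d,\alpha}(1)}$. The dependence on $N$ is optimal up to logarithmic factors, since a single unread coefficient can change the answer by $1/2$. Under the Exponential Time Hypothesis, the polynomial dependence on $1/\eps$ cannot be improved to $(1/\eps)^{o(1)}$ for $d\ge3$, because error $2^{-n-2}$ decides 3SAT.

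One would like the exponent of $1/\eps$ to be independent of $d$. We do not prove this. Section~\ref{sec:barrier} shows that a bound of $\poly(n^d,B,1/\eps)$ for all $d$ would resolve a long-standing problem on circuit lower bounds.

\medskip\noindent{\bf Related work.}
For $d=1$ there is a fully polynomial deterministic scheme, even with relative error \cite{GKMSVV11}. For $d=2$, De, Diakonikolas and Servedio \cite{DDS13} obtained time $\poly(n,2^{\poly(1/\eps)})$. The algorithm of \cite{DS14} covers all degrees, using a decomposition of polynomials whose bounds grow at an Ackermann-type rate (see the discussion in \cite{GKR18}).

Pseudorandom generators give counting algorithms in time $n^{(d/\eps)^{O(d)}}$ \cite{MZ13} and $n^{O_d(1)\poly(1/\eps)}$ \cite{Kan17}. For $d=2$, the exponent can be made subpolynomial in $1/\eps$ \cite{KR18}. Stronger derandomization results are known in Gaussian space \cite{Kan14,OST20,KM22,DK26}, and Servedio and Tan \cite{ST21} showed how to turn Gaussian counting algorithms into Boolean ones. For $d\ge2$ on the cube, none of these bounds is nearly linear in the input length, and none is polynomial in $1/\eps$.

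\medskip\noindent{\bf Our approach.}
Let $\dk(X,Y)=\sup_t|\Pr[X\ge t]-\Pr[Y\ge t]|$. We identify a polynomial with the random variable it defines on uniform inputs. The heart of the paper is the following reduction.

\begin{theorem}\label{thm:kernel}
Given $p$ and $\eps$ as in Theorem~\ref{thm:main}, one can compute deterministically, in time $\tO(NB)\cdot(1/\eps)^{2^{O(d)}}$, a multilinear polynomial $\tilde p$ of degree at most $d$ in $(1/\eps)^{2^{O(d)}}$ Boolean variables such that $\dk(p,\tilde p)\le\eps$. Its coefficients are integers of $B+O(\log 2N)$ bits.
\end{theorem}

The closest earlier result is the dimension reduction of Ghazi, Kamath and Raghavendra \cite{GKR18}, which is randomized and works in Gaussian space. Two obstacles stand in the way of Theorem~\ref{thm:kernel}, and each needs its own tool.

\medskip\noindent{\bf First contribution: a non-adaptive regularity lemma.}
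A polynomial on the cube need not be anticoncentrated. The usual remedy is a decision tree most of whose leaves are regular or nearly constant \cite{DSTW10,HKM14,MZ13}. This tree may have exponentially many leaves in $1/\eps$, and its paths query different variables. We instead compute one set $H$ of $(1/\eps)^{2^{O(d)}}$ variables that serves almost all paths. The observation behind this is that the top-degree parts of all restrictions lie in a space of small dimension, where leverage scores reveal every variable that could become influential. A decision tree appears only in the analysis.

\medskip\noindent{\bf Second contribution: deterministic merging of variables.}
The restrictions of $p$ to the variables outside $H$ span a space of small dimension. We identify variables with one another, up to sign, so that every polynomial in this space keeps its smooth statistics. Random identifications would work, as in CountSketch \cite{CCF04,CW13}, but trying all the seeds of a hash function costs at least another factor of $n$. We bound the error by a sum of approximate matrix multiplication errors. These can be evaluated exactly, in near-linear time, when variables are merged within small groups. Merging then proceeds level by level, in the spirit of deterministic matrix sketching \cite{Lib13}.

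\medskip
After the reduction we can afford any algorithm that is polynomial in the number of variables and in $1/\eps$. We give one in Section~\ref{sec:small}. It combines the Cauchy--Schwarz degree reduction of \cite{BNS92,Vio09} with a greedy choice of sample points, as in kernel herding \cite{CWS10}. Yin and Zhang \cite{YZ26} recently used a related greedy $L^2$ compression in deterministic counting for spin systems.

\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} contains background. Sections~\ref{sec:head} and~\ref{sec:merge} develop the two tools, and Section~\ref{sec:combine} proves Theorems~\ref{thm:kernel} and~\ref{thm:main}. Sections~\ref{sec:gauss} and~\ref{sec:moments} treat Gaussian inputs and absolute moments. Section~\ref{sec:barrier} discusses the exponent of $1/\eps$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and background}

Polynomials on the cube are multilinear and are written $q=\sum_S\hat q(S)x_S$. We have $\|q\|_2^2=\E q^2=\sum_S\hat q(S)^2$. The influence of variable $i$ is $\Inf_i(q)=\sum_{S\ni i}\hat q(S)^2$, and $\sum_i\Inf_i(q)\le d\Var q$ if $\deg q\le d$. We assume $d\ge1$ unless stated otherwise.

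For a set $A$ of variables, $q^{\setminus A}$ is $q$ with every monomial that meets $A$ deleted. We write $|\cdot|$ for the Euclidean norm of a vector and $\|\cdot\|_F$ for the Frobenius norm of a matrix. If $h$ is continuous with total variation $V$, then $|\E h(X)-\E h(Y)|\le V\dk(X,Y)$.

\begin{fact}[Hypercontractivity, see \cite{OD14}]\label{fact:hyper}
If $\deg q\le d$ and $s\ge2$, then $\|q\|_s\le(s-1)^{d/2}\|q\|_2$.
\end{fact}

In particular $\E|q|^3\le9^d\|q\|_2^3$. By the triangle inequality in $L^2$, any sum $Z$ of squares of polynomials of degree at most $d$ satisfies
\begin{equation}\label{eq:sos}
\E Z^2\le 9^d(\E Z)^2 .
\end{equation}
In the next two facts, $G$ is a standard Gaussian vector.

\begin{fact}[\cite{CW01}]\label{fact:cw}
If $q\ne0$ has degree at most $d$, then $\Pr[|q(G)|\le\delta\|q(G)\|_2]=O(d\delta^{1/d})$ for all $\delta>0$.
\end{fact}

\begin{fact}[\cite{MOO10}]\label{fact:moo}
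If $q$ is multilinear of degree at most $d$ and $\Inf_i(q)\le\tau\Var q$ for all $i$, then $\dk(q(x),q(G))=O(d\tau^{1/(8d)})$.
\end{fact}

Call $q$ \emph{$\tau$-regular} if $\Inf_i(q)\le\tau\|q\|_2^2$ for all $i$. The norm here includes the constant term.

\begin{lemma}\label{lem:regular}
There is an absolute integer constant $C$ such that the following holds for $\gamma\in(0,1/2]$ and $\tau=(\gamma/(Cd))^{16d}$. Every $\tau$-regular $q$ of degree at most $d$ satisfies $\Pr[|q|<\tau\|q\|_2]\le\gamma$.
\end{lemma}

\begin{proof}
We may assume $\|q\|_2=1$ and $\tau\le1/4$. If $\Var q\le\sqrt\tau$, then $|\E q|\ge1/\sqrt2$, and Chebyshev's inequality bounds the probability by $O(\sqrt\tau)$. Otherwise all influences are at most $\sqrt\tau\Var q$, and Facts~\ref{fact:cw} and~\ref{fact:moo} bound it by $O(d\tau^{1/(16d)})$.
\end{proof}

\subsection{The model}

We count bit operations on a random access machine, using quasi-linear time integer arithmetic. Polynomials and matrices are stored as sorted lists of their nonzero entries. We assume that every variable occurs in the input, so $n\le dN$. We also assume that accuracy parameters are reciprocals of integers. All computations are exact.

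We use one standard routine. Given $r$ integer polynomials of degree at most $d$, each with at most $N$ monomials and $B$-bit coefficients, exact Gram--Schmidt orthogonalization produces an orthogonal basis of their span in time $\tO(NB)(2dr)^{O(1)}$. The basis has integer coefficients of $r^{O(1)}\cdot O(B+\log 2N)$ bits.

\section{A non-adaptive regularity lemma}\label{sec:head}

\begin{theorem}\label{thm:head}
Given $p$ and $\eps$ as in Theorem~\ref{thm:main}, one can find, in deterministic time $\tO(NB)(1/\eps)^{2^{O(d)}}$, a set $H$ of $(1/\eps)^{2^{O(d)}}$ variables with the following property. Let $s(x_H)=\Var[p\mid x_H]^{1/2}$. Then for every $t\in\R$,
\[
\Pr_x\big[\,|p(x)-t|<\delta\, s(x_H)\,\big]\le\eps,
\]
where $\delta=(\eps/d)^{O(d^2)}$ depends only on $d$ and $\eps$.
\end{theorem}

Throughout this section let $\gamma=\eps/(4d)$, let $\tau$ be as in Lemma~\ref{lem:regular}, and set
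\[
\tau'=\frac{\tau^2}{32d\cdot81^d},\qquad
L=\frac{d}{\tau'}\cdot\frac{8\cdot9^d}{\gamma}=(d/\eps)^{O(d)}.
\]

\subsection{Anticoncentration from a robust top-degree part}

The first lemma uses the restriction argument of \cite{DSTW10,HKM14,MZ13}.

\begin{lemma}\label{lem:robust}
Let $1\le j\le d$. Let $P$ have degree at most $j$, and let $q$ be its homogeneous part of degree $j$. If $\|q^{\setminus A}\|_2\ge\sigma$ for every set $A$ of at most $L$ variables, then $\Pr[|P|<\tau\sigma]\le2\gamma$.
\end{lemma}

\begin{proof}
Reveal the input in rounds, and let $Q$ be the current restriction of $P$. If $Q$ is $\tau$-regular, stop. Otherwise reveal all variables with $\Inf_i(Q)>\tau'\|Q\|_2^2$, of which there are at most $d/\tau'$. Call the new restriction $Q'$.

As a function of the newly revealed bits, $\|Q'\|_2^2$ is a sum of squares of polynomials of degree at most $d$, and its mean is $\|Q\|_2^2$. By \eqref{eq:sos} and the Paley--Zygmund inequality,
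\[
\Pr\big[\|Q'\|_2^2\ge\tfrac12\|Q\|_2^2\big]\ge9^{-d}/4.
\]
Likewise, for an unrevealed variable $i$, $\Inf_i(Q')$ is such a sum of squares with mean $\Inf_i(Q)$. Summing over the unrevealed variables,
\[
\E\sum_i\Inf_i(Q')^2\le9^d\sum_i\Inf_i(Q)^2\le9^d d\tau'\|Q\|_2^4 .
\]
By Markov's inequality, the probability that some influence of $Q'$ exceeds $\frac\tau2\|Q\|_2^2$ is at most $4\cdot9^dd\tau'/\tau^2=9^{-d}/8$. Hence $Q'$ is $\tau$-regular with probability at least $9^{-d}/8$.

It follows that, with probability at least $1-\gamma$, the process stops within $8\cdot9^d/\gamma$ rounds. In that case the set $A$ of revealed variables has size at most $L$. Since $\deg P\le j$, the monomials of $q^{\setminus A}$ appear in the final $Q$ with unchanged coefficients, so $\|Q\|_2\ge\sigma$. The unrevealed bits are still uniform, and Lemma~\ref{lem:regular} completes the proof.
\end{proof}

\subsection{One set of variables for a whole subspace}

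The next lemma finds one set whose deletion is, for every polynomial in a subspace, almost as damaging as the deletion of any $L$ variables. Put $\Lambda=2dL(L+1)$.

\begin{lemma}\label{lem:universal}
Let $W$ be spanned by $r$ integer polynomials of degree at most $d$, each with at most $N$ monomials and $B$-bit coefficients. In time $\tO(NB)(\Lambda r)^{O(1)}$ one can find a set $U$ of at most $\Lambda r$ variables occurring in $W$ such that
\[
\|q^{\setminus A}\|_2\ge\tfrac12\|q^{\setminus U}\|_2\qquad\text{for all $q\in W$ and all $A$ with $|A|\le L$.}
\]
\end{lemma}

\begin{proof}
For a space $V$ with orthogonal basis $(v_a)$, define the leverage score
\[
\ell_i(V)=\sum_a\Inf_i(v_a)/\|v_a\|_2^2 .
\]
Then $\sum_i\ell_i(V)\le d\dim V$. By Cauchy--Schwarz, $\Inf_i(v)\le\ell_i(V)\|v\|_2^2$ for all $v\in V$.

Let $U_0=\emptyset$. For $k=0,\dots,L$ put $V_k=\{q^{\setminus U_k}:q\in W\}$ and
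\[
U_{k+1}=U_k\cup\{i:\ell_i(V_k)>1/(2L)\}.
\]
Each step takes one orthogonalization and adds at most $2dLr$ variables. Output $U=U_{L+1}$.

The $L+1$ sets $U_{k+1}\setminus U_k$ are disjoint, so a set $A$ with $|A|\le L$ misses one of them. For this $k$, every $i\in A$ has $\ell_i(V_k)\le1/(2L)$, because the variables of $U_k$ have score zero. Therefore
\[
\|q^{\setminus A}\|_2^2\ge\|q^{\setminus U_k}\|_2^2-\sum_{i\in A}\Inf_i(q^{\setminus U_k})\ge\tfrac12\|q^{\setminus U_k}\|_2^2\ge\tfrac12\|q^{\setminus U}\|_2^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:head}}

\begin{framed}
\noindent{\bf Find-Head.} Set $H_d=\emptyset$ and $P_d=p$. For $j=d,d-1,\dots,1$:
\begin{enumerate}
\item Collect the monomials of $P_j$ that have exactly $j$ variables outside $H_j$. Write their sum as $\sum_{T\subseteq H_j}x_Tq_T$, where each $q_T$ uses only variables outside $H_j$.
\item Apply Lemma~\ref{lem:universal} to the span $W_j$ of the nonzero $q_T$, obtaining a set $U$.
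\item Set $H_{j-1}=H_j\cup U$, \ $R_j=\sum_Tx_Tq_T^{\setminus U}$, and $P_{j-1}=P_j-R_j$.
\end{enumerate}
Output $H=H_0$.
\end{framed}

Each $P_j$ is a sum of some of the terms of $p$. By induction, \emph{every monomial of $P_j$ has at most $j$ variables outside $H_j$}. In particular $P_0$ depends only on $x_H$, and $p=P_0+\sum_{j=1}^dR_j$.

\medskip\noindent{\bf Size and running time.}
Suppose that $q_T\neq0$ in iteration $j$. Then $T=S\cap H_j$ for some monomial $S$ of $P_j$ with $|S\setminus H_j|=j$. For $j\le i\le d$, the monomial $S$ also occurs in $P_i$, and so $|T\setminus H_i|\le i-j$. In particular $|T|\le d-j$. List the elements of $T$ starting from the one most recently added. The $k$-th of them must then lie in $H_{j+k-1}$. Hence the number of such sets $T$ is at most
\[
r_j=\prod_{i=j}^{d-1}(|H_i|+1),\qquad r_d=1 .
\]
It follows that $|H_{j-1}|+1\le|H_j|+1+\Lambda r_j\le(\Lambda+1)r_j$, and so $r_{j-1}\le(\Lambda+1)r_j^2$. By induction, $(\Lambda+1)r_j\le(\Lambda+1)^{2^{d-j}}$. Thus $|H|\le(\Lambda+1)^{2^{d-1}}=(1/\eps)^{2^{O(d)}}$, and Lemma~\ref{lem:universal} gives the running time.

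\medskip\noindent{\bf Anticoncentration.}
Fix $t$ and $j$, and let $\sigma_j=\E[R_j^2\mid x_{H_j}]^{1/2}$. Condition on $x_{H_j}$. Then $P_j-t$ has degree at most $j$, and its part of degree $j$ is $q=\sum_Tx_Tq_T\in W_j$. Moreover $R_j=q^{\setminus U}$, so $\sigma_j=\|q^{\setminus U}\|_2$. Lemmas~\ref{lem:universal} and~\ref{lem:robust} show that
\[
|P_j-t|\ge\tau\sigma_j/2
\]
except with probability $2\gamma$. Since $H_j\subseteq H$, Markov's inequality shows that each of
\[
|R_j|\le\sigma_j/\gamma,\qquad \E[R_j^2\mid x_H]^{1/2}\le\sigma_j/\gamma
\]
fails with probability at most $\gamma$.

So with probability at least $1-4d\gamma=1-\eps$, all three inequalities hold for every $j$. Assume that they do, and put $K=2/(\tau\gamma)$. Then $|R_j|\le K|P_j-t|$, which gives $|P_{j-1}-t|\le(1+K)|P_j-t|$. Hence $|P_j-t|\le(1+K)^{d-j}|p-t|$ for all $j$. Finally,
\[
s(x_H)\le\sum_{j=1}^d\E[R_j^2\mid x_H]^{1/2}\le K\sum_{j=1}^d|P_j-t|\le(1+K)^d|p-t| .
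\]
This proves the theorem with $\delta=(1+K)^{-d}$. \qed

\section{Merging variables in a space of polynomials}\label{sec:merge}

A \emph{merging matrix} is a matrix $\Pi$ with entries in $\{0,\pm1\}$ and exactly one nonzero entry in each column. It describes the substitution $x=\Pi^{\top}y$, which sets each old variable equal to a new variable or its negation. A product of merging matrices is again a merging matrix.

\begin{theorem}\label{thm:merge}
Let $W$ be spanned by $r$ integer polynomials of degree at most $d$, each with at most $N$ monomials and $B$-bit coefficients. Let $\eta\in(0,1/2]$. In deterministic time $\tO(NB)(2^dr/\eta)^{O(1)}$ one can compute the images of these polynomials under a linear map $\Phi$ with the following properties.
\begin{enumerate}
\item $\Phi$ deletes some monomials and then applies a substitution given by a merging matrix. Its images are multilinear polynomials in a common set of $(2^dr/\eta)^{O(1)}$ variables.
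\item For every $q\in W$ with $\|q\|_2=1$, and every $\psi\in C^3(\R)$ with $|\psi'|,|\psi''|,|\psi'''|\le1$,
\[
|\E\psi(q)-\E\psi(\Phi q)|\le\eta .
\]
\end{enumerate}
\end{theorem}

\subsection{A deterministic sketch for a family of sparse matrices}

\begin{lemma}\label{lem:sketch}
Let $U_1,U_2,\dots$ be a finite list of matrices with $n$ rows each, $B$-bit integer entries, and $Z$ nonzero entries in total. Let $F=\sum_k\|U_k\|_F^2$ and $\zeta\in(0,1/2]$. In deterministic time $\tO((n+Z)B)\,\zeta^{-O(1)}$ one can find a merging matrix $\Pi$ with $n$ columns and $O(\zeta^{-3})$ rows such that $\Delta=\Pi^{\top}\Pi-I$ satisfies
\[
\sum_k\|U_k^{\top}\Delta U_k\|_F+\sum_u|u^{\top}\Delta u|\le\zeta F .
\]
Here $u$ ranges over all columns of all the matrices.
\end{lemma}

\begin{proof}
Append each column to the list as a one-column matrix. We must then keep the sum, over the enlarged list, of the changes in $U^{\top}U$ below $\zeta F$ in Frobenius norm. Call this sum the \emph{error}. The error controls the squared lengths of the columns. So as long as it is at most $\zeta F$, the current matrices have total squared Frobenius norm at most $2(F+\zeta F)\le4F$.

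Pad with zero rows to a power of two. We halve the number of rows repeatedly. Suppose there are now $2^h$ rows, and let $m$ be the least power of two with $m\ge(16h^2/\zeta)^2$. If $2^h<2m$, stop. In that case $2^h=O(1+h^4/\zeta^2)$, so $2^h=O(\zeta^{-3})$.

Otherwise, cut the rows into groups of $2m$. Within a group, each matrix consists of two blocks $X,Y$ of $m$ rows. Index these rows by $\mathbb F_2^{\log_2m}$, and for $\alpha,\beta$ in this space define a signed permutation matrix $D$ by
\[
(Dv)_b=(-1)^{\alpha\cdot b}v_{b+\beta}.
\]
Replace the two blocks by the single block $X+DY$, using the same $D$ everywhere. This applies a merging matrix. Since $D^{\top}D=I$, the group changes $U^{\top}U$ by $X^{\top}DY$ plus its transpose. The error therefore grows by at most $2\Sigma(D)$, where
\[
\Sigma(D)=\sum\|X^{\top}DY\|_F
\]
and the sum is over all matrices and groups.

For uniformly random $\alpha,\beta$ and any vectors $u,v$,
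\[
\E(u^{\top}Dv)^2=\E_\beta\sum_bu_b^2v_{b+\beta}^2=|u|^2|v|^2/m .
\]
Summing over pairs of columns and using Jensen's inequality gives
\[
\E\|X^{\top}DY\|_F\le\frac{\|X\|_F\|Y\|_F}{\sqrt m}\le\frac{\|X\|_F^2+\|Y\|_F^2}{2\sqrt m}.
\]
Thus $\E\Sigma(D)\le2F/\sqrt m$. Among the $m^2$ choices of $D$, take one that minimizes $\sum\lceil\|X^{\top}DY\|_F\rceil$. The squared norms are integers, so rounding up at most doubles each term. Hence $\Sigma(D)\le4F/\sqrt m$, and the error grows by at most $8F/\sqrt m\le\zeta F/(2h^2)$. The sum of these bounds over $h\ge1$ is less than $\zeta F$, as required.

It remains to bound the time. We compute the norms from the identity
\[
\|X^{\top}DY\|_F^2=\operatorname{Tr}\big(D^{\top}(XX^{\top})D(YY^{\top})\big).
\]
The $m\times m$ matrices $XX^{\top}$ and $YY^{\top}$ cost $O(m^2)$ operations per nonzero column. Each trace then costs $O(m^2)$ operations. Only pairs with a nonzero block need be considered. There are at most $2Z$ of them, since merging never increases the number of nonzero entries. So a step takes $O((n+Z)m^4)$ arithmetic operations, apart from sorting. We have $m=O(\zeta^{-2}\log^4 2n)$, there are $O(\log 2n)$ steps, and all numbers have $O(B+\log 2(n+Z))$ bits.
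\end{proof}

\subsection{Proof of Theorem \ref{thm:merge}}

Compute an orthogonal basis $(v_a)$ of $W$, and scale its members by powers of two so that $1\le\|v_a\|_2\le2$. The \emph{weight} of a monomial $S$ is $\sum_a\hat v_a(S)^2$, so the total weight is at most $4r$. Every $q\in W$ with $\|q\|_2=1$ has the form
\begin{equation}\label{eq:coords}
q=\sum_ac_av_a,\qquad\sum_ac_a^2\le1 .
\end{equation}
We apply each operation below to all the $v_a$ and to $q$. Representation \eqref{eq:coords} is then preserved, and $\hat q(S)^2$ is always at most the current weight of $S$. The algorithm itself looks only at the $v_a$. Set
\[
k=\frac{32d^2r}{\eta^2},\qquad
\lambda=\Big(\frac{\eta}{60\cdot9^ddr}\Big)^2,\qquad
K=\frac{5dr}{\lambda},\qquad
\zeta=\frac1{3\cdot2^dK}.
\]

\medskip\noindent{\bf Step 1: coloring.}
Give each pair of variables the total weight of the monomials containing it. These pair weights sum to at most $2d^2r$. Color the variables one at a time with $k$ colors, each time choosing the color that adds the least monochromatic pair weight. The monochromatic pairs then have weight at most $2d^2r/k=\eta^2/16$.

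Delete all monomials that contain a monochromatic pair. This moves $q$ by at most $\eta/4$ in $L^2$, so it changes $\E\psi(q)$ by at most $\eta/4$.

\medskip\noindent{\bf Step 2: forming blocks.}
For a set $C$ of variables, let $w(C)$ be the current total weight of the monomials that meet $C$. At this point $\sum_iw(\{i\})\le4dr$. At most $4dr/\lambda$ variables have $w(\{i\})>\lambda$, and we leave them unchanged.

Split the other variables of each color greedily into \emph{blocks}, closing a block as soon as its sum of $w(\{i\})$ reaches $\lambda$. Every block $C$ has $w(C)\le2\lambda$, and there are at most $k+4dr/\lambda\le K$ blocks. No monomial contains two variables of the same block.

\medskip\noindent{\bf Step 3: merging each block.}
Process the blocks in turn. Let $C$ be the current block. For a set $Y$ of variables outside $C$, define
\[
u_{a,Y}=\big(\hat v_a(Y\cup\{i\})\big)_{i\in C}\in\R^C .
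\]
For each set $S$, let $U_S$ be the matrix whose columns are the nonzero vectors $u_{a,Y}$ with $Y\supseteq S$. Each such vector is a column of at most $2^d$ of these matrices, including $U_\emptyset$. Hence $F=\sum_S\|U_S\|_F^2\le2^dw(C)$.

Apply Lemma~\ref{lem:sketch} to the nonempty matrices $U_S$, after clearing their common denominator. Substitute $x_C=\Pi^{\top}y$, where $y$ consists of new variables. Each monomial contains at most one variable of $C$, so the polynomials stay multilinear. The substitution simply replaces each $u_{a,Y}$ by $\Pi u_{a,Y}$.

This completes the definition of $\Phi$. The number of variables that remain is $4dr/\lambda+O(K\zeta^{-3})=(2^dr/\eta)^{O(1)}$. For each block the matrices have at most $2^dr^2N$ nonzero entries. Substitutions only form signed sums of existing coefficients. The time bound therefore follows from Lemma~\ref{lem:sketch}.

\medskip\noindent{\bf Block weights stay small.}
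We claim that $w(C)\le3\lambda$ when $C$ is processed. If this holds for the current block, then
\begin{equation}\label{eq:drift}
\zeta F\le3\cdot2^d\zeta\lambda=\lambda/K .
\end{equation}
The column bound in Lemma~\ref{lem:sketch} gives $\sum_{a,Y}\big||\Pi u_{a,Y}|^2-|u_{a,Y}|^2\big|\le\lambda/K$. So processing $C$ changes $w(C')$ by at most $\lambda/K$ for every other block $C'$. There are at most $K$ blocks, so the claim follows by induction. The same bound shows that the monomials meeting the new variables $y$ have weight at most $4\lambda$.

\medskip\noindent{\bf The error caused by one block.}
We use a Lindeberg replacement, as in \cite{MOO10,MZ13}. Let $z$ denote the variables outside $C$. Before and after the substitution, the polynomial $q$ equals
\[
q_0(z)+X\quad\text{and}\quad q_0(z)+X',\qquad\text{where }X=\langle x_C,\theta(z)\rangle,\quad X'=\langle y,\Pi\theta(z)\rangle .
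\]
Here $\theta(z)=\sum_Yu_Yz_Y$ and $u_Y=\sum_ac_au_{a,Y}$. Given $z$, both $X$ and $X'$ have mean zero, and their second moments are $|\theta|^2$ and $|\Pi\theta|^2$. Also $\|X\|_2^2,\|X'\|_2^2\le4\lambda$. Taylor's theorem and Fact~\ref{fact:hyper} give
\begin{equation}\label{eq:taylor}
|\E\psi(q_0+X)-\E\psi(q_0+X')|\le\tfrac12\E_z|\theta^{\top}\Delta\theta|+\tfrac13\,9^d(4\lambda)^{3/2}.
\end{equation}

To bound the first term, expand the quadratic form and group the pairs $(Y,Y')$ by their intersection:
\[
\theta^{\top}\Delta\theta=\sum_SQ_S,\qquad
Q_S=\sum_{Y\cap Y'=S}(u_Y^{\top}\Delta u_{Y'})\,z_{Y\triangle Y'} .
\]
For fixed $S$, any one monomial $z_{Y\triangle Y'}$ arises from at most $4^d$ pairs. By Cauchy--Schwarz, $\|Q_S\|_2\le2^d\|V_S^{\top}\Delta V_S\|_F$, where $V_S$ has the columns $u_Y$ for $Y\supseteq S$.

We can write $V_S=U_SJ$, where the column of $J$ indexed by $Y$ has the entries $c_a$ in the rows $(a,Y)$ and is zero elsewhere. These columns have disjoint supports and, by \eqref{eq:coords}, length at most one. So $J$ has operator norm at most one. Using Lemma~\ref{lem:sketch} and \eqref{eq:drift},
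\[
\E_z|\theta^{\top}\Delta\theta|\le\sum_S\|Q_S\|_2\le2^d\sum_S\|U_S^{\top}\Delta U_S\|_F\le2^d\lambda/K .
\]
Summing \eqref{eq:taylor} over at most $K$ blocks gives a total of at most
\[
2^d\lambda+\tfrac{40}3\,9^ddr\sqrt\lambda\le\eta/2 .
\]
Together with the error of Step 1, this proves the theorem. \qed

\section{Proof of Theorem \ref{thm:main}: counting over $\{-1,1\}^n$}\label{sec:combine}

\subsection{Reducing the number of variables: proof of Theorem \ref{thm:kernel}}

Obtain $H$ and $\delta$ from Theorem~\ref{thm:head}. Write
\[
p=\sum_{T\subseteq H}x_T(c_T+q_T),
\]
where $c_T\in\Z$ and each $q_T$ is a mean-zero polynomial in the variables outside $H$. At most $(|H|+1)^d$ of the $q_T$ are nonzero. Let $W$ be their span.

Fix a function $\phi\in C^3(\R)$ with values in $[0,1]$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. Let the integer $C_0$ bound its first three derivatives. Apply Theorem~\ref{thm:merge} to $W$ with $\eta=\eps\delta^3/C_0$, and output
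\[
\tilde p=\sum_{T\subseteq H}x_T(c_T+\Phi q_T).
\]
The running time and the number of variables are as claimed. The sum of the absolute values of the coefficients has not increased, which gives the bound on their length.

Fix $t$ and $x_H$. Then $p=c+q$ and $\tilde p=c+\Phi q$, where $c$ is a constant, $q\in W$, and $\|q\|_2=s:=s(x_H)$. If $s=0$, the two polynomials are the same constant. Otherwise, for $e\in\{0,1\}$ let
\[
\psi_e(u)=\phi\Big(\frac{c+su-t}{\delta s}-e\Big).
\]
The first three derivatives of $\psi_e$ are bounded by $C_0\delta^{-3}$. Hence $|\E\psi_e(q/s)-\E\psi_e(\Phi q/s)|\le\eps$. Taking $e=1$ for the lower bound and $e=0$ for the upper bound, we get
\[
\Pr[p\ge t+\delta s\mid x_H]-\eps\ \le\ \Pr[\tilde p\ge t\mid x_H]\ \le\ \Pr[p>t-\delta s\mid x_H]+\eps .
\]
Averaging over $x_H$ and using Theorem~\ref{thm:head},
\[
|\Pr[\tilde p\ge t]-\Pr[p\ge t]|\le\eps+\Pr[|p-t|<\delta s(x_H)]\le2\eps .
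\]
Running the algorithm with $\eps/2$ in place of $\eps$ proves Theorem~\ref{thm:kernel}. \qed

\subsection{Reducing the coefficients}

The next lemma is a special case of a theorem of Frank and Tardos \cite{FT87}. We recall their argument in order to check that the time is quasi-linear in the bit length.

\begin{lemma}\label{lem:ft}
Given $w\in\Z^m$ with $B$-bit entries, one can compute in time $\tO(B)(2m)^{O(1)}$ a vector $\bar w\in\Z^m$ with $O(m^3)$-bit entries such that $\sign\langle\bar w,u\rangle=\sign\langle w,u\rangle\in\{0,\pm1\}$ for all $u\in\{0,\pm1\}^m$.
\end{lemma}

\begin{proof}
Given $\alpha\in\mathbb Q^m$ and a rational $\rho\in(0,1)$, the algorithm of \cite{LLL82} finds in polynomial time an integer $k$ with $1\le k\le2^{m(m+1)/4}\rho^{-m}$ and a vector $v\in\Z^m$ with $\|k\alpha-v\|_\infty\le\rho$.

Let $w\ne0$ and $Q=2^{m^2}(4m)^m$. Round $w/\|w\|_\infty$ to precision $1/(4mQ)$ and apply this algorithm with $\rho=1/(4m)$. We get $k\le Q$ and $v$ such that
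\[
w'=kw-\|w\|_\infty v\qquad\text{satisfies}\qquad\|w'\|_\infty\le\|w\|_\infty/(2m).
\]
Since $v$ is integral, $\|v\|_\infty\le Q$. For the same reason, $w'$ vanishes at every coordinate where $|w_i|\in\{0,\|w\|_\infty\}$. Now
\[
k\langle w,u\rangle=\|w\|_\infty\langle v,u\rangle+\langle w',u\rangle,\qquad|\langle w',u\rangle|\le\|w\|_\infty/2 .
\]
So $\langle w,u\rangle$ has the sign of $\langle v,u\rangle$ if that is nonzero, and otherwise it has the sign of $\langle w',u\rangle$.

Repeat with $w'$, which has smaller support and smaller maximum norm. We reach the zero vector after producing $v^{(1)},\dots,v^{(s)}$ with $s\le m$. The vector $\bar w=\sum_i(2mQ)^{s-i}v^{(i)}$ has the required signs. The calls to \cite{LLL82} involve only $m^{O(1)}$-bit numbers, and the remaining work is $O(m^2)$ arithmetic operations on numbers of $B+O(m^3)$ bits.
\end{proof}

\subsection{Solving the reduced problem}\label{sec:small}

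\begin{lemma}\label{lem:small}
Let $q$ be an integer polynomial of degree at most $d\ge0$ on $\{-1,1\}^n$, with $\sum_S|\hat q(S)|<2^{b-1}$ for an integer $b\ge1$. Put $c=6n^2(b+d+1)^2$. In deterministic time $(c/\eps)^{O(2^d)}$ one can compute a list of points of $\{-1,1\}^n$ such that $\dk(q(a),q(x))\le\eps$, where $a$ is a uniform member of the list and $x$ is uniform on the cube.
\end{lemma}

We first bound the Kolmogorov distance by a quadratic form that depends only on differences of values. Define
\[
\kappa(u)=\sum_{l=0}^b\max\{0,\,1-|u|/2^l\}.
\]
This function takes values in $[0,b+1]$ and has total variation $2(b+1)$. For a finitely supported signed measure $\nu$ on $\Z$, let $\mathcal E(\nu)=\sum_{u,u'}\nu(u)\nu(u')\kappa(u-u')$.

\begin{lemma}\label{lem:energy}
If $\nu$ is supported on a set of $2^b$ consecutive integers, then $\nu([t,\infty))^2\le2(b+1)\,\mathcal E(\nu)$ for all $t$.
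\end{lemma}

\begin{proof}
The number of intervals of $2^l$ consecutive integers that contain both $u$ and $u'$ is $\max\{0,2^l-|u-u'|\}$. Hence
\[
\mathcal E(\nu)=\sum_{l=0}^b2^{-l}\sum_{|I|=2^l}\nu(I)^2,
\]
where $I$ ranges over intervals of integers.

Shift the dyadic intervals of lengths $1,2,\dots,2^b$ by a common uniform element of $\{0,\dots,2^b-1\}$, and call the resulting family $\mathcal G$. A given interval of length $2^l$ belongs to $\mathcal G$ with probability $2^{-l}$. Therefore $\E\sum_{I\in\mathcal G}\nu(I)^2=\mathcal E(\nu)$.

We have $\nu([t,\infty))=\nu(J)$ for an interval $J$ of at most $2^b$ integers. This $J$ is the disjoint union of the maximal members of $\mathcal G$ that it contains, and there are at most two of these of each length. By Cauchy--Schwarz, $\nu(J)^2\le2(b+1)\sum_{I\in\mathcal G}\nu(I)^2$. Now take expectations.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
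We use induction on $d$. If $q$ is constant, a single point suffices. Otherwise let $M=c/\eps^2$. We build $M$ points $a_1,\dots,a_M$ together, one coordinate at a time. Let $\mu_j$ be the distribution of $q$ when its first $j$ inputs are taken from a uniformly chosen $a_i$ and the others are uniform. It suffices to ensure that $\dk(\mu_j,\mu_{j-1})\le\eps/n$ for each $j$.

Suppose the first $j-1$ coordinates of each $a_i$ have been chosen. For $e=\pm1$ and $z\in\{-1,1\}^{n-j}$, write $f_{i,e}(z)=q(a_i,e,z)$. If we choose the next coordinates to be $s_1,\dots,s_M$, then
\[
\mu_j-\mu_{j-1}=\E_z\nu_z,\qquad
\nu_z=\frac1{2M}\sum_is_i\big(\delta_{f_{i,1}(z)}-\delta_{f_{i,-1}(z)}\big),
\]
where $\delta_u$ is the point mass at $u$. Moreover,
\[
\E_z\mathcal E(\nu_z)=\frac1{M^2}\sum_{i,i'}s_is_{i'}\Gamma_{ii'},\qquad
\Gamma_{ii'}=\frac14\sum_{e,e'=\pm1}ee'\,\E_z\,\kappa\big(f_{i,e}(z)-f_{i',e'}(z)\big).
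\]

All the $f_{i,e}$ have the same part of degree $d$, because a monomial of $q$ with $d$ variables in $z$ contains no other variable. So each difference $f_{i,e}-f_{i',e'}$ has degree at most $d-1$. Its coefficients have absolute sum less than $2^b$. We may therefore apply the algorithm recursively to each difference, with parameters $d-1$ and $b+1$ and accuracy $1/M$. This gives estimates $\tilde\Gamma_{ii'}$ with $|\tilde\Gamma_{ii'}-\Gamma_{ii'}|\le2(b+1)/M$.

Choose the signs in order, so that $s_i\sum_{i'<i}s_{i'}\tilde\Gamma_{ii'}\le0$. Since $\Gamma$ is symmetric and $\Gamma_{ii}\le b+1$,
\[
\E_z\mathcal E(\nu_z)\le\frac{b+1}M+\frac{2(b+1)}M=\frac{3(b+1)}M .
\]
Lemma~\ref{lem:energy} and Jensen's inequality now give $\dk(\mu_j,\mu_{j-1})\le(b+1)\sqrt{6/M}\le\eps/n$.

The recursion preserves $b+d$ and does not increase $n$, so the same $c$ works at every depth. The list sizes satisfy $M_1=c/\eps^2$ and $M_{h+1}=cM_h^2$, which gives $cM_h=(c/\eps)^{2^h}$. A call at depth $h\le d$ makes $O(nM_h^2)$ recursive calls. Its other work is polynomial in $M_d$, $(n+1)^d$ and $b$. The total time is $(c/\eps)^{O(2^d)}$.
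\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}.}
Apply Theorem~\ref{thm:kernel} with accuracy $\eps/2$. The resulting polynomial $\tilde p$ has $m=(1/\eps)^{2^{O(d)}}$ monomials. Apply Lemma~\ref{lem:ft} to its coefficient vector, and let $\bar p$ be the polynomial with the new coefficients.

For any two points $x,x'$, the vector $((x_S-x'_S)/2)_S$ has entries in $\{0,\pm1\}$. Hence $\tilde p(x)-\tilde p(x')$ and $\bar p(x)-\bar p(x')$ have the same sign. It follows that every set $\{\tilde p\ge t\}$ equals $\{\bar p\ge t'\}$ for some $t'$.

Apply Lemma~\ref{lem:small} to $\bar p$, with $b=O(m^3)$ and accuracy $\eps/2$. This takes time $(1/\eps)^{2^{O(d)}}$ and produces points $a_1,\dots,a_M$. Output $y_i=\tilde p(a_i)$. The uniform distribution on this list is within $\eps/2$ of the distribution of $\tilde p$, and hence within $\eps$ of the distribution of $p$. \qed

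\section{Deterministic approximate counting over $N(0,1)^n$}\label{sec:gauss}

\begin{corollary}
Theorem~\ref{thm:main} also holds when $x$ is a standard Gaussian vector. In this case $p$ need not be multilinear.
\end{corollary}

\begin{proof}
We use the multilinearization step of \cite{DS14}. Assume that $p$ is not constant. Expand it in products of the monic Hermite polynomials $\mathrm{He}_a$. This gives at most $2^dN$ terms, with integer coefficients. Let $K$ be a perfect square, and write $x_i=K^{-1/2}\sum_{l=1}^Kg_{il}$ with independent standard Gaussians $g_{il}$.

Let $q$ be the orthogonal projection of $p$ onto the multilinear polynomials in $g$. The generating function $e^{ux-u^2/2}$ shows that this projection replaces each factor $\mathrm{He}_a(x_i)$ by $a!K^{-a/2}e_a(g_{i1},\dots,g_{iK})$, where $e_a$ is the elementary symmetric polynomial. The squared norm of the factor is multiplied by $\prod_{j<a}(1-j/K)$, and distinct Hermite products remain orthogonal. Hence $\|p-q\|_2^2\le(d^2/K)\Var p$.

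Put $\rho=(d^2/K)^{1/3}$. By Chebyshev's inequality, $|p-q|\le\rho\sqrt{\Var p}$ except with probability $\rho$. Fact~\ref{fact:cw}, applied to $p-t$, then gives $\dk(p,q(g))=O(d\rho^{1/d})$. By symmetry among $g_{i1},\dots,g_{iK}$, every influence of $q$ is at most $(d/K)\Var q$. So for a suitable $K=(d/\eps)^{O(d)}$, Fact~\ref{fact:moo} shows that the distribution of $q$ on the Boolean cube is within $\eps/2$ of the distribution of $p$ on Gaussian inputs.

The polynomial $K^{d/2}q$ has integer coefficients and at most $(2K)^dN$ monomials. Apply Theorem~\ref{thm:main} to it with accuracy $\eps/2$, and divide the output by $K^{d/2}$. (The list now consists of rational numbers.)
\end{proof}

\section{Application: absolute moments in near-linear time}\label{sec:moments}

De and Servedio \cite{DS14} approximate absolute moments in time $O_{d,k,\eps}(1)\cdot\poly(n^d)$. Theorem~\ref{thm:main} improves this in the same way.

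\begin{corollary}
Given $p$ and $\eps$ as in Theorem~\ref{thm:main} and an integer $k\ge1$, one can compute a $(1\pm\eps)$-multiplicative approximation to $\mu=\E_{x\in\{-1,1\}^n}|p(x)|^k$ in deterministic time $\tO(NB)\cdot((2k)^k/\eps)^{2^{O(d)}}$.
\end{corollary}

\begin{proof}
Let $\sigma=\|p\|_2$, which we may assume is positive. H\"older's inequality and Fact~\ref{fact:hyper} give $\|p\|_1\ge3^{-d}\sigma$, so $\mu\ge3^{-dk}\sigma^k$. Fact~\ref{fact:hyper} also gives $\E p^{2k}\le(2k)^{dk}\sigma^{2k}$.

Choose an integer $R$ between $R_0=2(6k)^{dk}\sigma^k/\eps$ and $2R_0$, and let $h(u)=\min\{|u|^k,R\}$. Then
\[
0\le\mu-\E h(p)\le\E p^{2k}/R\le\eps\mu/2 .
\]
Run Theorem~\ref{thm:main} with accuracy $\eps'=\eps^2(18k)^{-dk}/16$, and output the average of the values $h(y_i)$. Since $h$ has total variation $2R$, this average is within $2R\eps'\le\eps\mu/2$ of $\E h(p)$.
\end{proof}

\section{The exponent of $1/\eps$}\label{sec:barrier}

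Random sampling has an exponent that does not depend on $d$. Matching it deterministically for all degrees would give a circuit lower bound that has been open since the work of Valiant \cite{Val77}. The argument is modeled on a similar implication for CNF satisfiability algorithms \cite{JMV15}.

\begin{proposition}
Suppose that a deterministic algorithm estimates $\Pr[p(x)\ge0]$ to within $\pm\eps$, for all degrees $d$, in time $(n^dB/\eps)^{O(1)}$. Then for every constant $a$, some language in $\mathrm E^{\mathrm{NP}}$ has no fan-in-two circuits of size $an$ and depth $a\log n$.
\end{proposition}

\begin{proof}
Consider a fan-in-two circuit of size $O(n)$ and depth $O(\log n)$. By Valiant's depth reduction \cite{Val77}, one can find in polynomial time $s=O(n/\log\log n)$ wires whose removal leaves depth at most $\frac12\log_2n$.

Fix values for these wires. The accepted inputs that produce these values are described by $s+1$ conditions, each on at most $\sqrt n$ variables. They form the set $\{p\ge0\}$, where $-p$ counts the violated conditions. This $p$ has degree at most $\sqrt n$, and after scaling it has integer coefficients of $O(\sqrt n)$ bits. The $2^s$ sets obtained in this way partition the accepted inputs. Estimating the measure of each to within $2^{-s-\sqrt n}$ gives the acceptance probability to within $2^{-\sqrt n}$, in total time $2^{o(n)}$.

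Ben-Sasson and Viola \cite{BV14} proved the following for any circuit class $\mathcal C$ that is efficiently closed under projections and negation. Consider an AND of $\poly(n)$ ORs, each of three circuits from $\mathcal C$ on $n+O(\log n)$ inputs. If one can distinguish, in deterministic time $2^n/n^{\omega(1)}$, whether such a function accepts all inputs or at most half of them, then some language in $\mathrm E^{\mathrm{NP}}$ has no circuits in $\mathcal C$.

Let $\mathcal C$ be the class in the statement, allowing all binary gates and allowing literals and constants as inputs. Each OR then has linear size and logarithmic depth. If the AND rejects half of the inputs, some OR rejects a $1/\poly(n)$ fraction of them. The estimate above detects this.
\end{proof}

The proposition does not speak to intermediate bounds. We leave open whether the exponent $2^{O(d)}$ in Theorem~\ref{thm:main} can be lowered to $\poly(d)$, and whether the running time can be made additive, of the form $\tO(NB)+\tO(B)(1/\eps)^{O_d(1)}$.

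\end{document}
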